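\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\begin{document}
\title[A subexponential diameter bound]{A subexponential diameter bound for finite simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $\diam(G)$ for the largest diameter of a connected Cayley graph of a finite group $G$. For simple groups of Lie type of rank $n$ over $\F_q$, the best bound valid for all $n$ and $q$ has been $q^{O(n(\log n)^2)}$, due to Halasi, Mar\'oti, Pyber and Qiao. We prove that $\diam(G)<q^{O(n^{5/6}\log n)}$. On the way we show, without the classification, that $\diam(G)<2^{O(\sqrt{\log|G|})}$ for every non-abelian finite simple group $G$. It follows that every subgroup of $\GL(V)$, for a finite vector space $V$, has diameter at most $|V|^{O(1)}$. This last bound is optimal up to the implied constant.
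\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite group. Generating sets will be taken to be symmetric and to contain $1$. For such a set $S$ and a real number $r\ge0$, let $S^r$ be the set of products of $\lfloor r\rfloor$ elements of $S$. The least $r$ with $S^r=G$ is the diameter $\diam_S(G)$ of the corresponding Cayley graph, and $\diam(G)$ is the largest of these diameters. Logarithms are to base $2$ and implied constants are absolute.

Babai's conjecture \cite{BS} predicts that $\diam(G)<(\log|G|)^{O(1)}$ for non-abelian simple $G$. After the work of Helfgott \cite{He} on $\mathrm{PSL}(2,p)$, it was proved for groups of Lie type of bounded rank by Pyber and Szab\'o \cite{PSz} and by Breuillard, Green and Tao \cite{BGT}. For the alternating group $\mathrm A_n$, the bound $2^{O(\sqrt{n\log n})}$ of Babai and Seress \cite{BS1} was reduced to a quasipolynomial one by Helfgott and Seress \cite{HS}.

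Much less is known for a classical group of large rank $n$ over $\F_q$. There are strong results for random generators \cite{EJ} and for generating sets containing a transvection \cite{GHS,Eb}. For arbitrary generators, Biswas and Yang \cite{BY} obtained the bound $q^{O(n(\log n+\log q)^3)}$, which Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ} improved to $q^{O(n(\log n)^2)}$. Bajpai, Dona and Helfgott \cite{BDH} proved the bound $(\log|G|)^{O(n^4)}$ for untwisted classical groups of characteristic large in terms of $n$. This is stronger than the bounds below when $q$ is huge, but in general the result of \cite{HMPQ} has remained the best available; see the introduction of \cite{EMST}. Our main result makes the exponent sublinear in the rank.

\begin{theorem}\label{main}
Let $G$ be a finite simple group of Lie type of rank at most $n$ over $\F_q$, where $n\ge2$. Then
$$\log\diam(G)=O\big(n^{5/6}(\log q)^{2/3}\log n\big).$$
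In particular, $\diam(G)<q^{O(n^{5/6}\log n)}$.
\end{theorem}

Breuillard and Tointon \cite{BT} gave a classification-free proof that non-abelian finite simple groups have diameter $|G|^{o(1)}$. The first half of our argument yields a quantitative form of this statement, also without the classification.

\begin{theorem}\label{general}
Every non-abelian finite simple group $G$ satisfies $\diam(G)<2^{O(\sqrt{\log|G|})}$.
\end{theorem}

For $\mathrm A_n$ this recovers the bound of \cite{BS1}, up to the constant in the exponent. For groups of Lie type it gives $2^{O(n\sqrt{\log q})}\le q^{O(n)}$. Combining it with \cite[Theorem 1.2]{HMPQ}, we obtain the following improvement of the bound $q^{O(n(\log n)^2)}$ proved there for subgroups of $\GL(n,q)$.

\begin{theorem}\label{linear}
If $V$ is a finite vector space and $G\le\GL(V)$, then $\diam(G)\le|V|^{O(1)}$.
\end{theorem}

A Singer cycle has diameter $\lfloor(|V|-1)/2\rfloor$, so only the constant in the exponent can be improved. Theorems \ref{main} and \ref{linear} do depend on the classification.

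Kornhauser, Miller and Spirakis \cite{KMS} asked whether transitive permutation groups have diameter polynomial in their degree. Eberhard, Maini, Sabatini and Tracey \cite[Corollary 1.5]{EMST} recently reduced this to two statements: $\diam(\mathrm A_n)\le n^{O(1)}$, and $\diam(G)\le|V|^{O(1)}$ for simple classical groups $G\le\mathrm{PGL}(V)$. Theorem \ref{general} proves the second, so only the alternating groups remain. We do not prove Babai's conjecture, which would replace the bound for $\diam(G)$ in Theorem \ref{main} by $(n\log q)^{O(1)}$.

The arguments of \cite{BY,HMPQ} raise matrices to powers which may be as large as $q^n$, so a different method is needed. We choose a generating set with the smallest possible spectral gap. If this gap is very small, a finitary form of Ozawa's proof \cite{Oz} of Gromov's theorem gives an approximate action of a large ball on a Euclidean space. The extremal choice forces this action to be discrete, and we deduce that the ball grows quickly. In a classical group, an entropy argument then finds a short element with many short elements in its centralizer. These generate a subgroup to which induction applies.

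\section{Proof of Theorem \ref{main}}

\subsection{Two propositions}

We state the two main ingredients here and prove them in Sections \ref{sec:growth} and \ref{sec:subgroups}. For a subgroup $F$ of a given group $G$, let $D(F)$ be the maximum of $\diam_S(G)$ over the generating sets $S$ containing $F$. Thus $D(1)=\diam(G)$, and for $r\ge1$
\begin{equation}\label{relative}
F\subseteq S^r\quad\text{implies}\quad \diam_S(G)\le rD(F).
\end{equation}

\begin{proposition}\label{growth}
There is a constant $c_1>0$ with the following property. Let $G$ be a sufficiently large non-abelian finite simple group, put $L=\log|G|$, and let $F$ be a subgroup of prime power order, possibly trivial. Then $G$ has a generating set $S\supseteq F$ such that
\begin{enumerate}
\item[(i)] $D(F)\le L^2\diam_S(G)$;
\item[(ii)] $\log|S^m|\ge c_1\log m\cdot\max\{\log m,\log|F|\}$ whenever $2^{(\log L)^2}\le m\le D(F)$.
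\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{general}]
We may assume that $G$ is large. Take $F=1$ and $m=\diam(G)$. Then either $\log m<(\log L)^2$ or $c_1(\log m)^2\le L$.
\end{proof}

A simple classical group $T$ is the quotient by scalars of a quasisimple group acting irreducibly on the natural module $V_T$. We regard odd-dimensional orthogonal groups in characteristic $2$ as symplectic groups, and in the few cases where there is a choice of $V_T$ we fix one.

\begin{fact}\label{classical}
Let $T$ be a simple classical group in characteristic $p$.
\begin{enumerate}
\item The order of $T$ is at most the cube of the order of a Sylow $p$-subgroup.
\item If $\dim V_T>8$, then $T$ has no non-trivial projective representation in characteristic $p$ of degree less than $\dim V_T$.
\item If $T$ is a section of $\GL(V)$, where $V$ is finite of characteristic $p$, then $|V_T|\le|V|^{12}$.
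\end{enumerate}
\end{fact}

\begin{proof}
Part (1) follows from the order formulae, and (2) is contained in \cite[Proposition 5.4.13]{KL}. The order formulae also give an $e$ with $p^{2e}\ge|V_T|$ such that all primitive prime divisors of $p^e-1$ divide $|T|$. If $e\le6$, then (3) is clear. Otherwise such a prime exists by Zsigmondy's theorem. It divides $|\GL(V)|$, so $p^e\le|V|$.
\end{proof}

\begin{proposition}\label{subgroup}
There is a constant $c_2>0$ with the following property. Let $V$ have dimension $n$ over a field $\F_q$ of characteristic $p$, where $n$ is sufficiently large and $\log q\le n$. Let $S$ generate an irreducible subgroup $G$ of $\GL(V)$, and suppose that $|S^m|\ge q^{kn}$ with $k\ge n^{2/3}\log n$. Then there is a $p$-subgroup $F\subseteq S^r$ with
$$|F|\ge q^{c_2k^3/n}\qquad\text{and}\qquad r\le 2^{O(n^{2/3}(\log n)^2+\log q\log n)}\,mh.$$
Here either $h=1$, or $h=\diam(T)$ for a simple classical section $T$ of $G$ in characteristic $p$ with $\dim V_T\le0.96n$ and $|T|\le|F|^3$.
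\end{proposition}

\subsection{The induction}

For groups of bounded rank, Theorem \ref{main} follows from Theorem \ref{general}. So let $G$ be a simple classical group in characteristic $p$, and write $V=V_G=\F_q^n$. Thus $n$ is now the dimension, and in the unitary case the original $q$ has been squared. This only affects the implied constant.

\begin{lemma}\label{recursion}
Suppose that $n$ is sufficiently large and $\log q\le n$. Put
$$x=n^{5/6}(\log q)^{1/2}\log n=n^{1/3}(\log|V|)^{1/2}\log n.$$
Then $\diam(G)\le2^{O(x)}h$, where $h=1$ or $h=\diam(T)$ for a simple classical section $T$ of $G$ in characteristic $p$ with $\dim V_T\le0.96n$.
\end{lemma}

\begin{proof}
Let $m=2^x$ and $L=\log|G|\le n^2\log q\le n^3$. Then $m\ge2^{(\log L)^2}$, and the bound for $r$ in Proposition \ref{subgroup} is at most $2^{O(x)}h$. We apply that proposition to full preimages of generating sets in the quasisimple group on $V$. The resulting $p$-subgroups embed in $G$.

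We may assume that $\diam(G)>m$. Proposition \ref{growth} with $F=1$ gives a generating set $S_0$ with $\log|S_0^m|\ge c_1x^2$. Hence Proposition \ref{subgroup} applies with $k=n^{2/3}\log n$. It yields a $p$-subgroup $F_1$ and a number $h_1$, and by \eqref{relative}
$$|F_1|\ge q^n,\qquad \diam(G)\le2^{O(x)}h_1D(F_1).$$
We are done if $D(F_1)\le m$.

Otherwise Proposition \ref{growth} with $F=F_1$ gives a generating set $S_1$ with
$$L\ge\log|S_1^m|\ge c_1x\log|F_1|.$$
In particular $\log|F_1|=O(L/x)$, so Theorem \ref{general} gives $\log h_1=O(\sqrt{L/x})=O(x)$. Moreover Proposition \ref{subgroup} applies to $S_1$ with $k=n^{5/6}$. It yields $F_2$ and $h_2$ with
$$|F_2|\ge q^{c_2n^{3/2}},\qquad D(F_1)\le2^{O(x)}h_2D(F_2).$$
Now $c_1x\log|F_2|>L$, so Proposition \ref{growth} forces $D(F_2)<m$. Therefore $\diam(G)\le2^{O(x)}h_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\log q>n$, then $\sqrt{\log|G|}\le n(\log q)^{1/2}\le n^{5/6}(\log q)^{2/3}$, and Theorem \ref{general} suffices. Let $\log q\le n$, and apply Lemma \ref{recursion} for as long as possible. This gives successive sections $G=T_0,T_1,\dots,T_j$ with $\dim V_{T_i}\le0.96^in$. By Fact \ref{classical}(3) we have $\log|V_{T_i}|=O(\log|V|)$, so the corresponding numbers $x$ have sum $O(n^{1/3}(\log|V|)^{1/2}\log n)$.

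The process ends either with $h=1$ or with a group $T_j$ which fails the hypotheses of the lemma. In the second case $(\dim V_{T_j})^2=O(\log|V_{T_j}|)$, and so $\log|T_j|=O((\log|V|)^{3/2})$. Using Theorem \ref{general} for $T_j$, we find in both cases that
$$\log\diam(G)=O\big(n^{5/6}(\log q)^{1/2}\log n+(n\log q)^{3/4}\big).$$
The last term is at most $n^{5/6}(\log q)^{2/3}$ because $\log q\le n$.
\end{proof}

\section{A growth theorem for simple groups}\label{sec:growth}

This section is devoted to Proposition \ref{growth}, whose notation we keep. We need the following version of a lemma of Milnor; compare \cite[Lemma 3.1]{EMST}.

\begin{fact}\label{milnor}
Let $S$ generate a finite group $M$ and let $Y\subseteq M$. Then the conjugates $y^x$ with $y\in Y$ and $x\in S^{\log|M|}$ generate the normal closure of $Y$.
\end{fact}

\begin{proof}
The subgroups $\langle y^x:y\in Y,\ x\in S^i\rangle$ increase strictly with $i$ until one of them is normal.
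\end{proof}

\subsection{An extremal generating set}

Let $\mathcal H$ be the real Hilbert space of functions on $G$ with sum zero, on which $G$ acts by left translation. Among all generating sets $X$ with $|X|\le3L$ and all $F$-fixed unit vectors $v\in\mathcal H$, choose a pair minimizing
$$\lambda=\frac1{2|X|}\sum_{x\in X}\|xv-v\|^2 .$$
Such pairs exist, since $F\ne G$ and any set of generators contains at most $L$ elements which already generate. We have $0<\lambda<2$. Put
$$S=FXF,\qquad \mu=\nu_F*\nu_X*\nu_F,\qquad b(g)=\frac{gv-v}{\sqrt{2\lambda}},$$
where $\nu_Y$ is the uniform probability measure on $Y$. The vector $v$ maximizes the quadratic form of the self-adjoint operator $\mu$ on the $F$-fixed unit vectors, so $\mu v=(1-\lambda)v$. Writing $|g|$ for the word length with respect to $S$, we have
\begin{equation}\label{cocycle}
b(gh)=b(g)+gb(h),\qquad \|b(g)\|\le\sqrt{3L}\,|g|.
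\end{equation}
The minimality of $\lambda$ also shows that
\begin{equation}\label{extremal}
\text{the elements $g$ with $\|b(g)\|<1$ do not generate $G$.}
\end{equation}

\begin{lemma}\label{gap}
We have $D(F)=O(L\lambda^{-1/2})$ and $\lambda^{-1/2}\le\sqrt{3L}\,\diam_S(G)$.
\end{lemma}

\begin{proof}
The first bound is the standard Chebyshev argument \cite{CFM}. A generating set $Y\supseteq F$ contains a generating set $X'$ with $|X'|\le3L$. By minimality, the spectrum of $\mu'=\nu_F*\nu_{X'}*\nu_F$ on $\mathcal H$ lies in $[-1,1-\lambda/2]$. A rescaled Chebyshev polynomial $f$ of degree $O(L\lambda^{-1/2})$ satisfies $f(1)=1$ and $|f|<1/|G|$ on this interval. Then all entries of $f(\mu')$ in the regular representation are positive, so $Y^{3\deg f}=G$.

The mean of $\|b(g)\|^2$ over $G$ is $1/\lambda$. With \eqref{cocycle} this gives the second bound.
\end{proof}

Let $s_1,s_2,\dots$ be independent with law $\mu$. Put $g_i=s_1\cdots s_i$, and let $\mu_i$ be the law of $g_i$. The next estimate is of a kind used in \cite{EK,BDKY,Oz}. Shannon entropy is denoted by $\Ent$.

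\begin{lemma}\label{hellinger}
For $g\in G$ and $i\ge1$ we have $\|\sqrt{g\mu_i}-\sqrt{\mu_i}\|_2\le4L|g|/\sqrt i$, and hence $\|g\mu_i-\mu_i\|_1\le8L|g|/\sqrt i$.
\end{lemma}

\begin{proof}
The mutual information of $s_1$ and $g_{i+1}$ equals $\Ent(\mu_{i+1})-\Ent(\mu_i)$. It is non-increasing in $i$ by the data processing inequality, so it is at most $L/i$. It is also the mean relative entropy of $s_1\mu_i$ with respect to $\mu_{i+1}$. Relative entropy dominates the squared $\ell^2$-distance of the square roots, and $\mu_i,\mu_{i+1}$ are left $F$-invariant. Thus
$$\frac1{|X|}\sum_{x\in X}\|\sqrt{x\mu_i}-\sqrt{\mu_{i+1}}\|_2^2\le L/i .$$
Each term is at most $3L^2/i$. Comparing $x$ with $1\in X$ proves the first bound for $g\in X$. It extends to $S$ by $F$-invariance and to $G$ by the triangle inequality. The second bound follows by Cauchy--Schwarz.
\end{proof}

\subsection{An almost invariant subspace}

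In this subsection $u$ is an integer with
\begin{equation}\label{range}
u\ge L^{10}\qquad\text{and}\qquad\lambda\le u^{-200},
\end{equation}
and $t=u^{40}$. Recall that $L$ is sufficiently large. Put $b_0(s)=b(s)+\sqrt{\lambda/2}\,v$. Then $\E b_0(s_1)=0$, and the covariance operator $\Sigma$ of $b_0(s_1)$ has trace at most $\E\|b(s_1)\|^2=1$. The random vector
\begin{equation}\label{martingale}
\beta=\sum_{i=0}^{t-1}g_ib_0(s_{i+1})=b(g_t)+\sqrt{\lambda/2}\,\sum_{i=0}^{t-1}g_iv
\end{equation}
is a sum of martingale differences. So it has mean zero and covariance operator $tC$, where
$$C=\frac1t\sum_{i=0}^{t-1}\sum_{x\in G}\mu_i(x)\,x\Sigma x^{-1}.$$
The operator $C$ is positive semidefinite and has trace at most $1$. It commutes with $F$, since replacing $s_1$ by $fs_1$, for $f\in F$, preserves its law and replaces $\beta$ by $f\beta$.

Let $\tau=u^{-8}$. At most $2/\tau$ eigenvalues of $C$ lie in $[\tau/2,\tau]$, so this interval contains an open subinterval of length $\tau^2/6$ free of eigenvalues. Let $P$ be the spectral projection of $C$ for the eigenvalues above this gap, and let $d$ be its rank. The following lemma is a finitary form of the argument of \cite{Oz}. Norms of operators are operator norms unless marked otherwise.

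\begin{lemma}\label{projection}
If $|g|\le u$, then $\|gP-Pg\|\le1/u$ and $\|(1-P)b(g)\|\le1/u$.
\end{lemma}

\begin{proof}
By Lemma \ref{hellinger}, the Hilbert--Schmidt norm satisfies
\begin{equation}\label{HS}
\|gCg^{-1}-C\|_{\rm HS}\le\frac1t\Big(2+\sum_{i=1}^{t-1}\frac{8Lu}{\sqrt i}\Big)\le\frac{18Lu}{\sqrt t}\le u^{-18}.
\end{equation}
In an orthonormal eigenbasis of $C$, each entry of $gP-Pg$ is in absolute value at most $6/\tau^2$ times the corresponding entry of $gC-Cg$. Hence $\|gP-Pg\|\le6u^{-2}$.

Let $w$ be a unit vector with $Pw=0$, and put $f(x)=\langle b(x),w\rangle$. Since $\mu v=(1-\lambda)v$,
$$(1-\lambda)^tf(g)=\sum_xf(x)\,(g\mu_t-\mu_t)(x).$$
Cauchy--Schwarz and Lemma \ref{hellinger} now give
$$\tfrac12|f(g)|\le4Lu^{-19}\big(\|f\|_{L^2(\mu_t)}+\|f\|_{L^2(g\mu_t)}\big).$$
We have $\langle Cw,w\rangle\le\tau$, and $\langle Cg^{-1}w,g^{-1}w\rangle\le2\tau$ by \eqref{HS}. Also $f(gx)=f(g)+\langle b(x),g^{-1}w\rangle$ and $|f(g)|\le u^2$. By \eqref{martingale}, the sum of the two norms is at most
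$$\sqrt{t\tau}+\sqrt{2t\tau}+u^2+2t\sqrt\lambda\le3u^{16}.$$
Thus $|f(g)|\le24Lu^{-3}\le1/u$.
\end{proof}

We now bound $d$ from both sides. The lower bound uses the contraction of commutators near the identity, familiar from proofs of Jordan's theorem and applied to approximate representations by Shalom and Tao \cite{ST}. Here it is played against \eqref{extremal}.

\begin{lemma}\label{discrete}
We have $\log|S^{u^{1/3}}|\le5d^2$ and $\log|F|\le7d$.
\end{lemma}

\begin{proof}
Put $\eps(g)=\|(g-1)P\|$. We claim that
\begin{equation}\label{separated}
\eps(g)>1/10\qquad\text{whenever } 1\le|g|\le2u^{1/3}.
\end{equation}
Let $g,h\in S^u$. Since $[g,h]-1=(hg)^{-1}\big((g-1)(h-1)-(h-1)(g-1)\big)$, Lemma \ref{projection} gives
\begin{align*}
\eps(g^h)&\le\eps(g)+2/u,\\
\eps([g,h])&\le2\eps(g)\eps(h)+4/u,\\
\|b([g,h])\|&\le\eps(g)\|b(h)\|+\eps(h)\|b(g)\|+4/u.
\end{align*}
Suppose that $a_0$ violates \eqref{separated}. Given $a_i\ne1$, its conjugates under $S^L$ generate $G$ by Fact \ref{milnor}. As $Z(G)=1$, there is $x_i\in S^L$ with $a_{i+1}=[a_i,a_i^{x_i}]\ne1$. Let $j=\lceil\log\log u\rceil$. We have $|a_i|+2L\le4^i(|a_0|+2L)$, so $|a_i|+4L\le\sqrt u$ for $i\le j$. Inductively $\eps(a_i)\le1/10$ and
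$$\eps(a_{i+1})\le2\eps(a_i)^2+5/u\le\max\{4\eps(a_i)^2,10/u\}.$$
Hence $\eps(a_j)\le\max\{0.4^{2^j},10/u\}=10/u$.

For each $y\in S^L$, the element $a_{j+1}^y$ is therefore a commutator of two elements of length at most $\sqrt u$ on which $\eps$ is at most $12/u$. So
$$\|b(a_{j+1}^y)\|\le24\sqrt{3Lu}/u+4/u<1.$$
These conjugates generate $G$, contrary to \eqref{extremal}. This proves \eqref{separated}.

By \eqref{separated} and Lemma \ref{projection}, the operators $PgP$ with $g\in S^{u^{1/3}}$ are at mutual distances greater than $1/10-2/u>1/11$. They lie in the unit ball of a normed space of dimension $d^2$. Comparing volumes, there are at most $23^{d^2}$ of them.

By \eqref{separated} again, $F$ acts faithfully on $\im P$. As $F$ has prime power order, it acts by monomial matrices in some orthonormal basis of the complexification. The index of the diagonal subgroup is a prime power dividing $d!$, so it is at most $2^d$. Dividing the unit circle into $63$ equal arcs, we see from \eqref{separated} that the diagonal subgroup has at most $63^d$ elements. Thus $|F|\le126^d$.
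\end{proof}

The upper bound for $d$ is obtained by maximizing a randomly tilted function, in the spirit of the Alexandrov--Bakelman--Pucci maximum principle.

\begin{lemma}\label{volume}
We have $|S^{u^{201}}|\ge u^d$.
\end{lemma}

\begin{proof}
Let $z$ be a standard Gaussian vector in $\mathcal H$. By the union bound, with probability at least $1/2$ we have $|\langle z,w\rangle|\le3\sqrt L\,\|w\|$ for all vectors $w$ of the form $gv$ or $gv-g'v$ with $g,g'\in G$. Fix such a $z$, put $r=u^{100}$, and let $g\in G$ maximize
$$\Phi(g)=r\langle z,b(g)\rangle-\tfrac12\|b(g)\|^2-|g|.$$
From $\Phi(g)\ge\Phi(1)=0$ we get $\|b(g)\|\le6r\sqrt L$ and $|g|\le\frac92Lr^2\le u^{201}$.

Put $y=g^{-1}(rz-b(g))$ and let $h\in S^t$. The inequality $\Phi(gh)\le\Phi(g)$ gives
$$\langle y,b(h)\rangle\le\tfrac12\|b(h)\|^2+t\le2Lt^2.$$
The choice of $z$ and the bound for $\|b(g)\|$ give
$$|\langle y,b(h)\rangle|\le9r\sqrt L\,\|b(h)\|\le16rLt,\qquad|\langle y,hv\rangle|\le9r\sqrt L.$$
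With $y$ fixed, consider the random variable $\xi=\langle y,\beta\rangle$. Since $r\sqrt\lambda\le1$, these bounds and \eqref{martingale} show that $-ru^{41}\le\xi\le u^{81}$. As $\E\xi=0$, expanding $\E(u^{81}-\xi)(\xi+ru^{41})\ge0$ yields $\E\xi^2\le ru^{122}$. On the other hand
$$\E\xi^2=t\langle Cy,y\rangle\ge\tfrac12u^{32}\|Py\|^2.$$
It follows that $\|Py\|\le ru^{-4}$.

So with probability at least $1/2$ some $g\in S^{u^{201}}$ satisfies $\|Pg^{-1}(z-b(g)/r)\|\le u^{-4}$. For a fixed $g$, the vector $Pg^{-1}z$ is a standard Gaussian in dimension $d$, and this inequality has probability at most $u^{-4d}$. Hence $|S^{u^{201}}|\ge u^{4d}/2$. This suffices, as $d\ge1$ by Lemma \ref{discrete}.
\end{proof}

\subsection{Proof of Proposition \ref{growth}}

Part (i) follows from Lemma \ref{gap}. That lemma also shows that every $m$ as in (ii) satisfies $m\le1/\lambda$.

Write $\gamma(m)=\log|S^m|$. If $L^{2020}\le m\le1/\lambda$, then $u=\lfloor m^{1/201}\rfloor\ge m^{1/202}$ satisfies \eqref{range}. Lemmas \ref{discrete} and \ref{volume} give
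$$\gamma(m)\ge\frac{\log m}{202}\,\max\Big\{\sqrt{\gamma(m^{1/1000})/5},\ \frac{\log|F|}7\Big\}.$$
This proves the part of (ii) involving $F$. It also shows that $\theta(m)=\gamma(m)/(\log m)^2$ satisfies $\theta(m)\ge c\,\theta(m^{1/1000})^{1/2}$ in this range, for a constant $0<c<1$.

Now let $m$ be as in (ii), and let $i$ be least such that $m'=m^{1000^{-i}}<L^{2020}$. Then $m'\ge L^2$, so $\gamma(m')\ge1$, and iteration gives
$$\theta(m)\ge c^2\,\theta(m')^{2^{-i}}\ge c^2(2020\log L)^{-2^{1-i}}.$$
Since $\log m\ge(\log L)^2$, we have $1000^i>(\log L)/2020$. Hence $\theta(m)\ge c^2/2$ for large $L$. This proves Proposition \ref{growth}, and with it Theorem \ref{general}.

\section{Large $p$-subgroups of linear groups}\label{sec:subgroups}

We turn to Proposition \ref{subgroup}, and adopt its notation. Call a subgroup $M\le\GL(V)$ \emph{narrow} if all composition factors of the $M$-module $\overline V=V\otimes\overline{\F}_q$ have dimension at most $0.96n$. The main task is to find a narrow subgroup containing many short elements.

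\subsection{Subspaces in approximately general position}

Subgroups of $\GL(V)$ have order less than $2^{n^3}$. So for any generating set $Y$ of such a subgroup and any integer $r_0\ge0$, there is an integer $r$ with
\begin{equation}\label{folner}
r_0\le r\le r_0+n^{13},\qquad|Y^{r+1}|\le(1+n^{-10})|Y^r|.
\end{equation}
If $g$ is uniform in $Y^r$ and $y\in Y$, then the laws of $g$ and $yg$ are within $n^{-10}$ in total variation. We exploit this through a stable version of the Harder--Narasimhan argument that irreducible objects are semistable.

\begin{lemma}\label{submodular}
Let $Y$ generate a group acting irreducibly on a space $V'$ of dimension $n'\le n$, over any field. Let $f$ be a real function on the subspaces of $V'$, taking finitely many values, such that
$$f(W+W')+f(W\cap W')\le f(W)+f(W'),\qquad|f(yW)-f(W)|\le n^{-2}$$
for all $W,W'$ and all $y\in Y$. Then every subspace $W$ of dimension $w$ satisfies
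$$f(W)\ge(1-w/n')f(0)+(w/n')f(V')-1/4.$$
\end{lemma}

\begin{proof}
Let $W$ minimize
$$\Psi(W)=f(W)-(1-w/n')f(0)-(w/n')f(V')+w(n'-w)/n^2.$$
If $yW\ne W$ for some $y\in Y$, the strict concavity of the last term gives
$$\Psi(W+yW)+\Psi(W\cap yW)\le\Psi(W)+\Psi(yW)-2n^{-2}<2\Psi(W),$$
which is impossible. So $W$ is $0$ or $V'$, and $\Psi\ge0$ everywhere.
\end{proof}

\begin{lemma}\label{element}
If $Y$ generates a subgroup of $\GL(V)$ which is not narrow, then some element of $Y^{n^{17}}$ has narrow centralizer in $\GL(V)$.
\end{lemma}

\begin{proof}
If all eigenspaces of $z$ on $\overline V$ have dimension at most $0.96n$, then the centralizer of $z$ is narrow. Indeed, it preserves the spaces $\ker(z-\zeta)^i$, whose successive quotients have dimension at most $\dim\ker(z-\zeta)$. Let $V'$ be a composition factor of the $\langle Y\rangle$-module $\overline V$ of dimension $n'>0.96n$. It is enough to find $z$ whose eigenspaces on $V'$ have codimension at least $n'/20$. From now on all elements act on $V'$.

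Some $y\in Y$ is not scalar. If $y$ is not as required, then its commutator $g$ with a suitable element of $Y$ satisfies $1\le\rank(g-1)\le n'/10$.

Consider any $g$ with this property, and put $U=\im(g-1)$ and $e=\dim U$. Let $x$ be uniform in a ball $Y^r$ satisfying \eqref{folner} with $r_0=0$. Lemma \ref{submodular}, applied to $f(W)=\E\dim(W+xU)$, gives
$$\E\dim(U+xU)\ge2e-e^2/n'-1/4.$$
The same holds for the dual module. For matrices $a,a'$, Sylvester's rank inequality gives
$$\rank(a-a')\ge\dim(\im a+\im a')+\dim(\im a^{\mathsf T}+\im a'^{\mathsf T})-\rank a-\rank a'.$$
Take $a=g-1$ and $a'=xax^{-1}$. We find that for some $x$ the element $g'=g^{-1}xgx^{-1}$ satisfies
$$2e\ge\rank(g'-1)\ge2e-2e^2/n'-1/2\ge1.3e.$$
After at most $3\log n$ such steps we reach $z$ with $n'/10<\rank(z-1)\le n'/5$. Its eigenspaces are as required, and its length is at most $n^3(4+2n^{13})\le n^{17}$.
\end{proof}

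\subsection{Orbits of tuples of vectors}

We may assume that $m$ is an integer. For $r\ge m$ the number $\log_q|S^r|$ lies between $1$ and $n^2$. Hence some $r_0=n^{32i}m$ with $i=O(n^{2/3}\log n)$ satisfies $|S^{n^{32}r_0}|\le|S^{r_0}|^{1+n^{-2/3}}$. Apply \eqref{folner} to $S$ and $r_0$, and let $A$ be the resulting ball. Its radius is at most $2^{O(n^{2/3}(\log n)^2)}m$. Increasing $k$, we may assume that $|A|=q^{kn}$. Then $n^{2/3}\log n\le k\le n$ and
\begin{equation}\label{tripling}
|A^{n^{18}}|\le K|A|,\qquad\text{where } K=q^{kn^{1/3}}.
\end{equation}

Entropies are now taken to base $q$. For a subspace $U\le V$, we write $g\bmod U$ for the map $V\to V/U$ induced by a matrix $g$.

\begin{lemma}\label{fibres}
For every $U\le V$, each fibre of the map $g\mapsto g\bmod U$ on $A$ has at most $K|A|q^{1-k\codim U}$ elements.
\end{lemma}

\begin{proof}
Let $g$ be uniform in $A$. The function $f(U)=\Ent(g\bmod U)$ is submodular, with $f(0)=kn$ and $f(V)=0$. For $s\in S$ we have $f(sU)=\Ent(s^{-1}g\bmod U)$. This differs from $f(U)$ by at most $n^{-2}$, by \eqref{folner} and Fano's inequality. Lemma \ref{submodular} gives $f(U)\ge k\codim U-1$, so there are at least $q^{k\codim U-1}$ non-empty fibres.

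The fibres are the intersections of $A$ with the right cosets of the subgroup $N=\{y\in G:(y-1)V\le U\}$. So each has at most $|A^2\cap N|$ elements. Moreover $A^3$ contains at least $|A^2\cap N|$ elements of each coset meeting $A$. Now use \eqref{tripling}.
\end{proof}

Put $t=\lfloor k^2/(250n)\rfloor$, so that $t\ge n^{1/3}(\log n)^2/251$. Call a tuple $\mathbf v\in V^t$ \emph{good} if $|A\mathbf v|\ge q^{tn-kt/8}$.

\begin{lemma}\label{good}
At least three quarters of the tuples in $V^t$ are good.
\end{lemma}

\begin{proof}
Choose $g\in A$ and $v_1,v_2,\ldots\in V$ uniformly and independently. Given $g$, the points $Z_i=(v_i,gv_i)$ are independent and uniform in the graph of $g$, which is a subspace of $V\oplus V$. Put
$$\omega_j=(Z_1,\dots,Z_j),\qquad e_j=\Ent(Z_{j+1}\mid\omega_j),\qquad\delta_j=2n-e_j.$$
By exchangeability, $0\le\delta_0\le\delta_1\le\dots\le n$. For $\mathbf v=(v_1,\dots,v_t)$ we have
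$$\E\log_q|A\mathbf v|\ge\Ent(g\mathbf v\mid\mathbf v)=tn-\sum_{j<t}\delta_j\ge tn-t\delta_t.$$
By Markov's inequality it suffices to prove that $\delta_t\le k/32$.

Fix $j$ with $t<j\le2t$. Let $(g_1,X_1),(g_2,X_2),\dots$ be conditionally independent copies of $(g,Z_{j+1})$ given $\omega_j$. Put
$$U_i=\sum_{a\le i}\im(g_a-g_1),\qquad\kappa_i=\E\codim U_i,\qquad I=\lfloor3n^{1/3}\rfloor.$$
We estimate $\kappa_I$ in two ways.

\smallskip
(a) \emph{We have $\kappa_I\le6tn/k$.} Let $\rho=\dim(U_{i+1}/U_i)$, which is the rank of $(g_{i+1}-g_1)\bmod U_i$. There are at most $q^{2n\rho}$ linear maps $V\to V/U_i$ of rank $\rho$. Conditioning on $\rho$ and using Lemma \ref{fibres}, we get
$$\Ent(g_{i+1}\mid g_1,\dots,g_i)\le\log_q(n+1)+2n(\kappa_i-\kappa_{i+1})+kn^{1/3}+kn+1-k\kappa_i.$$
The left side is at least $\Ent(g\mid\omega_j)\ge kn-jn$. Since $\log_q(n+1)+kn^{1/3}+1\le jn$, it follows that
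$$\kappa_{i+1}\le\Big(1-\frac k{2n}\Big)\kappa_i+j.$$
Thus $\kappa_I\le n(1-\frac{k}{2n})^{I-1}+2jn/k\le1+4tn/k\le6tn/k$.

\smallskip
(b) \emph{We have $\delta_j\le\kappa_I+3I(\delta_j-\delta_{j-1})$.} We begin with the computation behind the entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}, in the form given in \cite[Appendix A]{GGMT}. Write $\Ent'$ for entropy conditional on $\omega_{j-1}$. Put $X_a'=Z_j-X_a$ and
$$B=X_1+X_2-Z_j=X_1-X_2'=X_2-X_1'.$$
Given $g_a$ and $\omega_{j-1}$, each of $Z_j,X_a,X_a'$ is uniform in the graph of $g_a$. So each has $\Ent'$-entropy $e_{j-1}$. The pair $(B,X_1)$ is determined by $(X_1,X_2')$, and $(B,X_1')$ is determined by $(X_1',X_2)$. Together these pairs determine $(Z_j,X_1,X_2)$, which has $\Ent'$-entropy $e_{j-1}+2e_j$. Submodularity therefore gives
$$\Ent'(B)+e_{j-1}+2e_j\le\Ent'(B,X_1)+\Ent'(B,X_1')\le4e_{j-1}.$$
Consequently $\Ent(X_1+X_2\mid\omega_j)\le\Ent'(B)\le e_j+3(e_{j-1}-e_j)$.

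The entropy increments of a random walk are non-increasing (\cite{KV}; see the proof of Lemma \ref{hellinger}). Applying this for each value of $\omega_j$, we obtain
$$\Ent(X_1+\dots+X_I\mid\omega_j)\le e_j+3I(e_{j-1}-e_j).$$
If we also condition on $g_1,\dots,g_I$, then $X_1+\dots+X_I$ is uniform in the sum of their graphs. That subspace has dimension $n+\dim U_I$. So the left side is at least $2n-\kappa_I$, which proves (b).

\smallskip
Together, (a) and (b) say that
$$\delta_{j-1}-\frac{6tn}k\le\Big(1-\frac1{3I}\Big)\Big(\delta_j-\frac{6tn}k\Big)\qquad(t<j\le2t).$$
As $t/(3I)\ge\ln n$ for large $n$, we conclude that $\delta_t\le6tn/k+1\le7tn/k<k/32$.
\end{proof}

We can now produce a large centralizer. The passage from few conjugates to many commuting elements is the orbit--stabilizer argument for sets used in \cite{He,HS}.

\begin{lemma}\label{narrow}
There is a narrow subgroup $M\le G$ with $|M\cap A^2|\ge q^{kt/4}$.
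\end{lemma}

\begin{proof}
Let $w=\lfloor k/2\rfloor$. Choose a uniformly random $w$-dimensional subspace, and then a uniformly random $t$-tuple in it. This tuple is linearly dependent with probability at most $q^{t-w}\le1/8$, and otherwise is uniform among the independent tuples of $V^t$. Its law is thus within $1/4$ of the uniform law in total variation. By Lemma \ref{good}, there is a subspace $W$ of dimension $w$ such that at least half of the tuples in $W^t$ are good.

Let $Y$ be the set of elements of $A^2$ fixing $W$ pointwise. By the pigeonhole principle $|Y|\ge|A|q^{-nw}\ge q^{kn/2}$, so we are done if $\langle Y\rangle$ is narrow. Otherwise Lemma \ref{element} gives an element $z\in A^{2n^{17}}$ which fixes $W$ pointwise and has narrow centralizer $M$ in $G$.

Let $\mathcal C=\{aza^{-1}:a\in A\}$, and let $\Omega$ be the set of tuples $a\mathbf v$ with $a\in A$ and $\mathbf v$ good. Every element of $\mathcal C$ fixes at least $q^{wt}/2$ tuples in $\Omega$. Conversely, if $\mathbf u\in\Omega$, then $|A^2\mathbf u|\ge q^{tn-kt/8}$, and the set $\mathcal C_{\mathbf u}$ of elements of $\mathcal C$ fixing $\mathbf u$ satisfies
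$$|A^2\mathbf u|\,|\mathcal C_{\mathbf u}|\le|A^2\mathcal C_{\mathbf u}|\le K|A|.$$
Double counting gives $|\mathcal C|\,q^{wt}/2\le K|A|q^{kt/8}$. Since $\log_qK=kn^{1/3}=o(kt)$, we obtain
\[
|M\cap A^2|\ge|A|/|\mathcal C|\ge q^{wt-kt/8}/(2K)\ge q^{kt/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{subgroup}}

We use the following known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(i)] A completely reducible subgroup of $\GL(n,q)$ has a normal subgroup $E$ of index at most $q^{O(n\log n)}$ which is a central product of at most $n$ quasisimple groups (possibly none), whose simple quotients are classical in characteristic $p$. Moreover $|Z(E)|<q^n$.
\item[(ii)] Every $p$-subgroup of $\GL(n,q)$ has diameter at most $(4pn^2\log_pq)^{2+\log n}$.
\item[(iii)] A direct product of at most $n$ simple groups of Lie type, each of untwisted rank at most $n$ and diameter at most $h$, has diameter $O(n^4h)$.
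\item[(iv)] Every element of a finite quasisimple group is a product of two commutators.
\end{enumerate}
\end{theorem}

Part (ii) and the bound for $|Z(E)|$ are shown in \cite[Section 4]{HMPQ}. Part (iii) is due to Dona \cite[Theorem 1.1]{Dona}, and (iv) to Liebeck, O'Brien, Shalev and Tiep \cite{LOST}. The rest of (i) is \cite[Theorem 3.3]{HMPQ}, except that alternating quotients are allowed there. These can be absorbed into the index. Indeed, if they have degrees $a_i$ and $\ell\in\{5,7\}$ differs from $p$, then the group contains an elementary abelian $\ell$-subgroup of rank $\sum\lfloor a_i/\ell\rfloor$. This rank is at most $n$, so $\sum a_i\le14n$, and the product of the corresponding quasisimple factors has order $n^{O(n)}$.

Take $M$ from Lemma \ref{narrow} and put $Y=M\cap A^2$. Subgroups of narrow groups are narrow, so we may assume that $M=\langle Y\rangle$. Let bars denote images modulo $O_p(M)$. The group $\overline M$ acts faithfully and completely reducibly on the direct sum of the composition factors of $V$. Let $E\trianglelefteq\overline M$ be as in (i), and let $Y_1$ be the set of elements of $Y^2$ with image in $E$. Then $|Y_1|\ge|Y|/|\overline M:E|$.

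By Fact \ref{milnor}, the normal closure $R$ of $Y_1$ in $M$ is generated by elements of $Y^{2n^3+2}$. As $\overline R$ is normal in $E$, we have $\overline R=E_1Z$, where $Z=\overline R\cap Z(E)$ and $E_1$ is the product of some of the quasisimple factors of $E$. Write $\overline R/Z=T_1\times\dots\times T_s$ with $T_i$ simple. Let $h$ be the maximum of the $\diam(T_i)$, or $1$ if $s=0$. Each quasisimple factor acts non-trivially on a composition factor of the $M$-module $\overline V$. Since $M$ is narrow, Fact \ref{classical}(2) gives $\dim V_{T_i}\le0.96n$.

By (iii), every coset of $Z$ in $\overline R$ meets the image of $Y^{O(n^7h)}$. A commutator in $\overline R$ depends only on the cosets of its entries. So by (iv) every element of $E_1$ has a preimage in $Y^{O(n^7h)}$. Choose such preimages for the elements of a Sylow $p$-subgroup $Q$ of $E_1$, and let $F$ be generated by these together with $Y^4\cap O_p(M)$. Then $F$ is a $p$-group with $\overline F=Q$. By (ii) and the bound for the radius of $A$, it lies in a ball $S^r$ with $r$ as required.

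By Fact \ref{classical}(1), we have $|T_i|\le|Q|^3\le|F|^3$ and $|\overline R|\le q^n|Q|^3$. By the pigeonhole principle, $|Y^4\cap O_p(M)|\ge|Y_1|/|\overline R|$. Therefore
$$|F|^3\ge|Q|^3\,|Y^4\cap O_p(M)|\ge q^{-n}|Y_1|\ge q^{kt/4-O(n\log n)}.$$
Finally $kt\ge k^3/(251n)$ and $k^3/n\ge n(\log n)^3$. Hence $|F|\ge q^{c_2k^3/n}$ for a constant $c_2>0$. This proves Proposition \ref{subgroup}, and with it Theorem \ref{main}.

\section{A polynomial bound for arbitrary linear groups}

It remains to prove Theorem \ref{linear}. Let $G\le\GL(V)$, where $V$ has characteristic $p$. By \cite[Theorem 1.2]{HMPQ} we have $\diam(G)\le|V|^{O(1)}h^2$, where $h$ is the largest diameter of a classical composition factor of $G$ in characteristic $p$, and $h=1$ if there is none. For such a factor $T$, Fact \ref{classical}(3) gives
$$\log|T|\le(\log|V_T|)^2=O\big((\log|V|)^2\big).$$
Theorem \ref{general} now shows that $h\le|V|^{O(1)}$, and Theorem \ref{linear} follows.

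\end{document}
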